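\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Nul}{\mathcal{N}}
\newcommand{\mix}{\mathrm{mix}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}

\title[Kohn's Theorem in Gevrey Classes]{A Tilted Morrey-Kohn-H\"ormander Inequality and Kohn's Theorem in Gevrey Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every bounded pseudoconvex domain $\Omega\subset\cx^n$ with smooth boundary, we determine the Gevrey classes in which the $\dbar$-problem is solvable up to the boundary. There is a finite number $\gamma(\Omega)$, depending only on the CR structure of $b\Omega$, such that solvability in all degrees holds in the class of order $\sigma>1$ if and only if $\sigma>\gamma(\Omega)$. No Stein neighborhood basis and no Gevrey regularity of the boundary are assumed. On the worm domain $W_\beta$ the critical order is $2\beta/\pi-1$, so no single Gevrey class works for all domains. The existence theorem comes from an exponentially weighted $L^2$ estimate on an annulus whose hole is $\Omega$.
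\end{abstract}

\maketitle

\section{Introduction}

A basic theorem of Kohn \cite{Koh73} (see \cite[Chapter 6]{ChSh01}) says that on a bounded pseudoconvex domain $\Omega\subset\cx^n$ with smooth boundary, the equation $\dbar u=f$ can be solved in $\mathcal C^\infty(\ol\Omega)$ whenever $f$ is $\dbar$-closed and smooth on $\ol\Omega$. The same statement for forms that are real-analytic on $\ol\Omega$ is true if $\ol\Omega$ has a Stein neighborhood basis, but it is false in general. The obstruction is found on the worm domains of Diederich and Forn\ae ss \cite{DiFo77}: when the winding is large, all functions holomorphic near the closure extend to a fixed larger set. The Gevrey classes $G^\sigma$, $1<\sigma<\infty$, form the standard scale between these two kinds of regularity. This raises the question of whether Kohn's theorem holds in any of them, and if so, in which.

Earlier results need more than pseudoconvexity. When the boundary is itself of Gevrey class and a subelliptic estimate holds, one can study the Gevrey regularity of the canonical solution (see \cite{Tar73}). The closest work to ours is that of Chaumat and Chollet \cite{ChCh88,ChCh93}. Following Dufresnoy's results on Whitney jets \cite{Duf79}, they constructed kernels which solve the $\dbar$-equation in ultradifferentiable classes on $s$-H-convex compact sets. This hypothesis asks for a Stein neighborhood basis with quantitative control (see also \cite{SiSt18}), so it excludes worm domains with large winding. Kohn's own proof uses a different weight for each Sobolev order and ends with a Mittag-Leffler argument, and it yields no bound on the growth of the derivatives. We know of no previous existence theorem in any Gevrey class on a general smoothly bounded pseudoconvex domain, and of no previous necessary condition.

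In this paper we answer the question for every such domain and every $\sigma>1$. The answer involves the D'Angelo form of the boundary. This form was used by Boas and Straube \cite{BoSt93} in the study of global regularity, and it computes the Diederich-Forn\ae ss and Steinness indices by work of Liu \cite{Liu19}, Yum \cite{Yum19}, and Adachi and Yum \cite{AdYu21}. We show that Gevrey solvability is equivalent to the differential inequality that describes the Steinness index, taken in a range of the parameter where it no longer produces Stein neighborhoods.

Our starting point is the method of Chakrabarti and Harrington \cite{ChHa18}, which builds on work of Shaw \cite{Sha85} and of Li and Shaw \cite{LiSh13}. They view $\Omega$ as the hole of an annulus. A modified Morrey-Kohn-H\"ormander identity on the pseudoconcave side gives an $L^2$ estimate with mixed boundary conditions, and this is converted into a $W^1$ estimate on the hole. An important feature of their identity is that its error term contains only first derivatives of the tangential vector fields. We run the same scheme with the weight $\exp(b\rho^{-1/(\sigma-1)})$, where $\rho$ is a defining function. By the principle of pseudoanalytic extension \cite{Dyn93}, this weight on the annulus corresponds to Gevrey regularity on the hole. The difficulty is that the level sets of $\rho$ outside $\Omega$ need not be pseudoconvex, and the weight magnifies their negative Levi eigenvalues. We overcome it by integrating by parts along complex hyperplanes that are tilted away from the level sets, in the direction of the D'Angelo form.

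The converse requires a different argument. From high-order Taylor coefficients of Gevrey holomorphic functions we build a plurisubharmonic function of a point and a direction, and from that function we extract a defining function. The general plan of turning solvability into a statement about plurisubharmonic functions is familiar from H\"ormander's work on real-analytic solutions of equations with constant coefficients \cite{Hor73}.

\section{Preliminaries and Statement of Results}

Throughout, $\Omega\subset\cx^n$, $n\geq2$, is a bounded pseudoconvex domain with $\mathcal C^\infty$ boundary. A defining function is a function $\rho\in\mathcal C^\infty(\cx^n)$ which is negative on $\Omega$, positive off $\ol\Omega$, and has $d\rho\neq0$ on $b\Omega$. We fix a ball $B\supset\ol\Omega$ and let $D=B\setminus\ol\Omega$.

\subsection{Gevrey Classes}
For $\sigma>1$ and $A>0$, let $G^{\sigma,A}(\ol\Omega)$ be the Banach space of $f\in\mathcal C^\infty(\ol\Omega)$ with
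\[
\norm{f}_{\sigma,A}=\sup_{\alpha}\sup_{\Omega}\frac{|\partial^\alpha f|}{A^{|\alpha|}\,(|\alpha|!)^{\sigma}}<\infty,
\]
where $\partial^\alpha$ runs over all real partial derivatives. Set $G^\sigma(\ol\Omega)=\bigcup_A G^{\sigma,A}(\ol\Omega)$, and let $G^\sigma_{p,q}(\ol\Omega)$ be the space of $(p,q)$-forms with coefficients in this class. We always write
\[
a=\frac1{\sigma-1},\qquad\text{so that}\qquad \frac1{a+1}=1-\frac1\sigma .
\]

\subsection{The Critical Order}
We identify $X\in\cx^n$ with the vector $\sum X^j\partial/\partial z_j$ and put $H\psi(X,Y)=\sum\psi_{j\bar k}X^j\ol{Y^k}$. Near $b\Omega$ define
\[
N=\Big(\sum_k|\rho_k|^2\Big)^{-1}\sum_j\rho_{\bar j}\frac{\partial}{\partial z_j},\qquad \omega(Y)=H\rho(Y,N).
\]
Thus $N\rho=1$, and $\omega$ is the D'Angelo $(1,0)$-form of $\rho$. For $z\in b\Omega$, the null space of the Levi form is
\[
\Nul_z=\{L\in\cx^n: L\rho(z)=0,\ H\rho(L,L)=0\}.
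\]
Its elements are called null vectors. For $L\in\Nul_z$ set
\begin{equation}\label{eq:kappa}
\kappa(L)=H\big(\log|X\rho|\big)(L,L),
\end{equation}
where $X$ is a constant vector with $X\rho(z)\neq0$. The choice of $X$ is immaterial by Lemma~\ref{lem:null}. In the notation of \cite{AdYu21}, $\kappa=-\dbar_b\omega$.

\begin{defn}
The \emph{critical order} $\gamma(\Omega)$ is the infimum of the numbers $\sigma>0$ for which some defining function satisfies
\begin{equation}\label{eq:S}
\kappa(L)>\frac1\sigma|\omega(L)|^2\qquad\text{for every null vector }L\neq0.
\end{equation}
\end{defn}

The unit null vectors form a compact set, so \eqref{eq:S} can be achieved precisely when $\sigma>\gamma(\Omega)$. By \cite[Sections 2--4]{AdYu21}, $\gamma(\Omega)$ depends only on the CR structure of $b\Omega$. The strong Steinness index of $b\Omega$ equals $1/(1-\gamma(\Omega))$ if $\gamma(\Omega)<1$, and is infinite otherwise.

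\subsection{Results on the $\dbar$-Problem}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Omega\subset\cx^n$, $n\geq2$, be a bounded pseudoconvex domain with $\mathcal C^\infty$ boundary, and let $\sigma>1$. The following are equivalent.
\begin{enumerate}
\item[(a)] For $0\leq p\leq n$ and $1\leq q\leq n$, every $\dbar$-closed $f\in G^\sigma_{p,q}(\ol\Omega)$ equals $\dbar u$ for some $u\in G^\sigma_{p,q-1}(\ol\Omega)$.
\item[(b)] There are $A,C>0$ such that, whenever $0<d=\dist(\zeta,\Omega)\leq1$, there are holomorphic functions $g_1,\dots,g_n$ on $\Omega$ with
\[
\sum_{j=1}^n(z_j-\zeta_j)g_j(z)=1,\qquad \norm{g_j}_{\sigma,A}\leq\exp(Cd^{-a}).
\]
\item[(c)] $\sigma>\gamma(\Omega)$.
\end{enumerate}
\end{thm}

In particular, (a) is invariant under smooth CR diffeomorphisms of the boundary, although such maps need not preserve Gevrey classes. The proof that (a) implies (b) uses only the bidegrees $(0,q)$ with $1\leq q\leq n-1$. For $n\geq 3$ we do not determine in which of these bidegrees solvability fails when $\sigma\leq\gamma(\Omega)$.

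The critical order is always finite. It can be bounded by the curvature quantity of \cite{ChHa18}, namely $\eta^2=\sum_{j,k}|L_j\rho_k|^2$, where $\rho$ is the signed distance to $b\Omega$ and $L_j=\partial/\partial z_j-\rho_jN$.

\begin{cor}\label{cor:bound}
Suppose that $\Omega$ lies in a ball of radius $R$, and that $\eta\leq\eta_0$ at the weakly pseudoconvex points, where $\eta_0>0$. Then (a) holds for every $\sigma>2(1+2R\eta_0)^2$.
\end{cor}

For $\beta>\pi/2$, let $\chi\geq0$ be a smooth, even, convex function on $\mathbb R$ whose zero set is $[-\beta+\pi/2,\beta-\pi/2]$. The worm domain is
\[
W_\beta=\big\{(z,w)\in\cx^2: z\neq0,\ |w-e^{i\log|z|^2}|^2<1-\chi(\log|z|^2)\big\}.
\]

\begin{cor}\label{cor:worm}
Let $\sigma>1$. Every $\dbar$-closed form in $G^\sigma_{0,1}(\ol{W_\beta})$ is $\dbar$ of a function in $G^\sigma(\ol{W_\beta})$ if and only if $\sigma>2\beta/\pi-1$.
\end{cor}

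\subsection{Statement of the Main Inequality}
We take the forms $dz^J\wedge d\bar z^K$ to be orthonormal, and we let $\norm{\cdot}_\psi$ be the norm of $L^2(D,e^{-\psi})$. A Hermitian form $\Theta$ on $\cx^n$ acts on $(p,s)$-forms by
\[
\Theta(w,w)=\sum_{J,K}{}'\sum_{j,k}\Theta_{j\bar k}\,w_{J,jK}\ol{w_{J,kK}},
\]
which is understood to be zero if $s=0$. This expression is monotone in $\Theta$. It is at most $|w|^2$ times the sum of the $s$ largest eigenvalues of $\Theta$. For an orthogonal projection $P$ of $\cx^n$, we denote by $\tr_P\Theta$ the trace of $\Theta$ on the range of $P$. Finally, $dS$ is surface measure on $b\Omega$ divided by $|\nabla\rho|$.

\begin{thm}\label{thm:tilted}
Let $U\Subset B$ be a neighborhood of $b\Omega$. Let $P$ be a $\mathcal C^1$ field of orthogonal projections on $U\setminus\Omega$ whose range at points of $b\Omega$ is $\ker\partial\rho$, and let $\psi\in\mathcal C^2(\ol D)$ be real. If $w\in\mathcal C^1_{p,s}(\ol D)\cap\dom\dbar^*_\psi$ has compact support in $U\setminus\Omega$, then
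\begin{multline}\label{eq:tilted}
\norm{\dbar w}_\psi^2+\norm{\dbar^*_\psi w}_\psi^2\geq\int_{b\Omega}\big(\tr_PH\rho\,|w|^2-H\rho(w,w)\big)e^{-\psi}dS\\
+\int_D\big(H\psi(w,w)-\tr_PH\psi\,|w|^2-C_n|\nabla P|^2|w|^2\big)e^{-\psi}dV,
\end{multline}
where $C_n$ depends only on $n$. The boundary integral is nonnegative.
\end{thm}

If $P$ projects onto the complex tangent spaces of the level sets of the signed distance, this follows from the identity of \cite{ChHa18}. Integration by parts in other selected directions appears in \cite{HaRa15}. We need the present form because only first derivatives of our projections will be uniformly bounded.

\section{Pointwise Computations}

Write $\rho_{XL}=\sum\rho_{jk}X^jL^k$ and $\rho_{XL\bar L}=\sum\rho_{jk\bar l}X^jL^k\ol{L^l}$. Let $\mathcal S$ be the manifold of pairs $(z,L)$ with $z$ near $b\Omega$ and $L\rho(z)=0$, and define $\lambda(z,L)=H\rho(L,L)$ on $\mathcal S$. The next lemma collects facts about the D'Angelo form (compare \cite{BoSt93,AdYu21}) in the shape that we need.

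\begin{lem}\label{lem:null}
Let $L\in\Nul_z$. The number $\kappa=\kappa(L)$ does not depend on $X$. With $\omega=\omega(L)$, we have for all $X\in\cx^n$
\begin{equation}\label{eq:null}
H\rho(X,L)=\ol\omega\,X\rho,\qquad \rho_{XL\bar L}-\ol\omega\,\rho_{XL}=\kappa\,X\rho .
\end{equation}
At the point $(z,L)$ of $\mathcal S$ we have $d\lambda=(\kappa-|\omega|^2)\,d\rho$. If $\rho$ is replaced by $e^h\rho$, then $\omega$ and $\kappa$ are replaced by $\omega+Lh$ and $\kappa+Hh(L,L)$.
\end{lem}

\begin{proof}
The Levi form is semidefinite, so $L$ lies in its kernel. Pairing $L$ with $X-(X\rho)N$ gives the first identity.

The restriction of $\lambda$ to $\{\rho=0\}$ has a minimum at $(z,L)$. Hence $d\lambda=Q\,d\rho$ there for some real number $Q$. For real $t$, consider the curve in $\mathcal S$ given by
\[
z(t)=z+tX,\qquad L(t)=L-\big(L\rho(z(t))\big)N(z(t)).
\]
Its velocity satisfies $\dot L(0)=-(\rho_{XL}+\omega\ol{X\rho})N$. Therefore
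\[
2Q\Re X\rho=2\Re\big(\rho_{XL\bar L}-\ol\omega\rho_{XL}-|\omega|^2X\rho\big).
\]
Both sides are real parts of complex linear functions of $X$, so $\rho_{XL\bar L}-\ol\omega\rho_{XL}=(Q+|\omega|^2)X\rho$. On the other hand, the first identity shows that \eqref{eq:kappa} equals $\Re\big((\rho_{XL\bar L}-\ol\omega\rho_{XL})/X\rho\big)$. Thus $\kappa=Q+|\omega|^2$.

For every smooth $f$ we have
\begin{equation}\label{eq:restrict}
L(\rho f)=\ol L(\rho f)=0,\qquad H(\rho f)(L,L)=0\qquad\text{at }z.
\end{equation}
The transformation rules follow from this and from $X(e^h\rho)=e^h(X\rho+\rho Xh)$, because $\ol\omega=\ol L(X\rho)/X\rho$.
\end{proof}

By \eqref{eq:restrict}, $Lh$ and $Hh(L,L)$ make sense for null $L$ even if $h$ is defined only on $b\Omega$.

\begin{lem}\label{lem:outside}
Suppose that $\sigma>1$ and that $\rho$ satisfies \eqref{eq:S}. There are $c,\rho_0>0$ such that, at points of $\ol D$ where $\rho\leq\rho_0$,
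\[
H\rho(L,L)+\frac{\rho}{a+1}|\omega(L)|^2\geq c\rho|L|^2\qquad\text{whenever }L\rho=0.
\]
\end{lem}

\begin{proof}
Near $\{\rho=0\}$, write the unit sphere bundle in $\mathcal S$ as the product of a compact manifold and an interval, with coordinates $(y,\rho)$. Then $\lambda(y,\rho)=\lambda(y,0)+\rho\lambda_1(y,\rho)$, where $\lambda(y,0)\geq0$ and $\lambda_1$ is smooth. At the zeros of $\lambda(\cdot,0)$, Lemma~\ref{lem:null} gives
\[
\lambda_1+\frac{|\omega|^2}{a+1}=\kappa-\frac{|\omega|^2}\sigma>0 .
\]
The left side is therefore at least some $c>0$ in a neighborhood of this compact set. Outside that neighborhood $\lambda(y,0)$ has a positive lower bound, and it suffices to take $\rho_0$ small.
\end{proof}

\section{Integration by Parts and the Main Inequality}

Let $w\in\mathcal C^1_{p,s}(\ol D)\cap\dom\dbar^*_\psi$ vanish near $bB$. As $-\rho$ defines $D$ near $b\Omega$, the classical Morrey-Kohn-H\"ormander identity \cite[Proposition 4.3.1]{ChSh01} reads
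\begin{equation}\label{eq:MKH}
\norm{\dbar w}^2_\psi+\norm{\dbar^*_\psi w}^2_\psi=\norm{\ol\nabla w}^2_\psi+\int_DH\psi(w,w)e^{-\psi}dV-\int_{b\Omega}H\rho(w,w)e^{-\psi}dS .
\end{equation}
Here $\ol\nabla w$ is the collection of all $\bar z_j$-derivatives of the coefficients of $w$. For $s=0$ the identity is trivial. As in \cite{ChHa18}, the task is to bound the gradient term from below.

\begin{lem}\label{lem:gradient}
In the setting of Theorem~\ref{thm:tilted}, every $\mathcal C^1$ function $f$ with compact support in $U\setminus\Omega$ satisfies
\[
\norm{\ol\nabla f}^2_\psi\geq\int_{b\Omega}\tr_PH\rho\,|f|^2e^{-\psi}dS-\int_D\big(\tr_PH\psi+C_n|\nabla P|^2\big)|f|^2e^{-\psi}dV.
\]
\end{lem}

\begin{proof}
On $b\Omega$ the columns of the matrix $P=(P_{jl})$ lie in $\ker\partial\rho$. So the forms $\alpha^l=f\sum_jP_{jl}\,d\bar z_j$ belong to $\dom\dbar^*_\psi$. Apply \eqref{eq:MKH} to each of them and add the results:
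\begin{equation}\label{eq:sum}
0\leq\sum_l\norm{\dbar^*_\psi\alpha^l}_\psi^2=\int_D\big(J+\tr_PH\psi\,|f|^2\big)e^{-\psi}dV-\int_{b\Omega}\tr_PH\rho\,|f|^2e^{-\psi}dS,
\end{equation}
where
\[
J=\sum_l\big(|\ol\nabla\alpha^l|^2-|\dbar\alpha^l|^2\big)=\sum_{j,k,l}(fP_{jl})_{\bar k}\,\ol{(fP_{kl})_{\bar j}} .
\]
Let $\xi$ be the column vector $(f_{\bar k})_k$, and let $\partial_j=\partial/\partial z_j$. Since $P^*=P=P^2$, expanding the product gives
\[
J=|P\xi|^2+2\Re\Big(\bar f\sum_j\big(P(\partial_jP)\xi\big)_j\Big)+O\big(|\nabla P|^2|f|^2\big).
\]
Differentiating $P^2=P$ shows that $P(\partial_jP)P=0$. We may therefore replace $\xi$ by $(I-P)\xi$ in the middle term, and we obtain
\[
J\leq|P\xi|^2+|(I-P)\xi|^2+C_n|\nabla P|^2|f|^2=|\ol\nabla f|^2+C_n|\nabla P|^2|f|^2 .
\]
Substituting this in \eqref{eq:sum} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tilted}]
Apply Lemma~\ref{lem:gradient} to each coefficient of $w$ and use \eqref{eq:MKH}. This gives \eqref{eq:tilted}. On $b\Omega$, the vectors $(w_{J,jK})_j$ lie in $\ker\partial\rho$. Hence $H\rho(w,w)=\Theta_0(w,w)$ for the form $\Theta_0=H\rho(P\cdot,P\cdot)$. Pseudoconvexity means that $\Theta_0\geq0$, so $\Theta_0(w,w)\leq(\tr\Theta_0)|w|^2=\tr_PH\rho\,|w|^2$.
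\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Sufficiency}

In this section we prove that (c) implies (a). The index $p$ plays no role, so we take $p=0$.

\subsection{Gevrey extensions}
We use Whitney's extension theorem in Gevrey classes \cite{Bru80}: for $\sigma>1$, a Whitney jet of class $G^\sigma$ on a compact set is the jet of a $G^\sigma$ function on the whole space. Any two points of $\ol\Omega$ are joined in $\ol\Omega$ by a path of length comparable to their distance. So each element of $G^\sigma(\ol\Omega)$ defines such a jet.

\begin{lem}\label{lem:gevrey}
For each $A>0$ there are $A',b,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] Every $\dbar$-closed form $f$ with $\norm f_{\sigma,A}\leq1$ has an extension $\tilde f$, compactly supported in $B$, whose $G^{\sigma,A'}$ norm on $\cx^n$ is at most $C$, and such that $|\dbar\tilde f|\leq C\exp(-b\rho^{-a})$ on $D$.
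\item[(ii)] If (a) holds and $f$ as in (i) has bidegree $(0,q)$ with $q\geq1$, then $f=\dbar u$ with $\norm u_{\sigma,A'}\leq C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the Banach space of closed forms in $G^{\sigma,A}(\ol\Omega)$. For (i), let $X_j$ be the space of $G^{\sigma,j}$ forms supported in a fixed compact neighborhood of $\ol\Omega$ in $B$, and let $T$ be restriction. For (ii), let $X_j$ be the space of $(0,q-1)$-forms in $G^{\sigma,j}(\ol\Omega)$, and let $T=\dbar$. In both cases, $\{(x,y)\in X_j\times Y:Tx=y\}$ is a Banach space, and the projections of these spaces cover $Y$ as $j$ runs over $\mathbb N$. By the theorems of Baire and Banach, one of the projections is onto and open. This gives the norm bounds.

The form $\dbar\tilde f$ vanishes on $\Omega$. At distance $d$ from $\Omega$, Taylor's formula gives $|\dbar\tilde f|\leq C(C_1d)^k(k!)^{\sigma-1}$ for every $k\geq 0$. Choose $k=\lfloor(eC_1d)^{-a}\rfloor$, and note that $d$ is comparable to $\rho$ on $D$.
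\end{proof}

For the rest of the section, $\rho$ is a defining function that satisfies \eqref{eq:S}. The main step is the following.

\begin{prop}\label{prop:annulus}
Let $2\leq r\leq n$ and $b>0$. Let $g\in L^2_{0,r}(B)$ be $\dbar$-closed and vanish on $\Omega$, and suppose that $\int_D|g|^2e^{b\rho^{-a}}dV<\infty$. Then there is $v\in L^2_{0,r-1}(B)$, vanishing on $\Omega$, such that $\dbar v=g$ on $B$ and $\int_D|v|^2e^{b\rho^{-a}}dV<\infty$.
\end{prop}

\subsection{The weights and the tilted hyperplanes}
We approximate $\rho^{-a}/a$ by functions that are smooth on $\ol D$. For small $\eps>0$ and $\rho_1=\max_{\ol B}\rho$, put
\[
E(x)=x^{a+1}+\eps x^{1/2},\qquad M(x)=\frac{E(x)}{E'(x)},\qquad F_\eps(\rho)=\int_\rho^{\rho_1}\frac{dy}{E(y+\eps^2)} .
\]
As $\eps$ decreases to $0$, the nonnegative functions $F_\eps(\rho)$ increase to $(\rho^{-a}-\rho_1^{-a})/a$. In this subsection and the next, constants are independent of $\eps$. Since $\frac12E\leq xE'\leq(a+1)E$ and $x^2|E''|\leq CE$, we have
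\[
\frac x{a+1}\leq M(x)\leq2x,\qquad|M'(x)|\leq C .
\]
At a point of $\ol D$ we abbreviate
\[
x=\rho+\eps^2,\qquad G=\frac1{E(x)},\qquad m=M(x),\qquad\mu=M(x)-M(\eps^2).
\]
Then $\mu=0$ on $b\Omega$, and
\begin{equation}\label{eq:small}
|\mu|\leq Cx,\qquad|\nabla\mu|\leq C,\qquad 0\leq m-\mu\leq2\eps^2,\qquad G\eps^2\leq1 .
\end{equation}
The Hessian $\Theta$ of $-F_\eps(\rho)$ is
\[
\Theta(X,Y)=G\Big(H\rho(X,Y)-\frac1m\,X\rho\;\ol{Y\rho}\Big).
\]

Let $\rho_0$ be small and $\eps^2\leq\rho_0$. Where $0\leq\rho\leq\rho_0$, let $P$ be the orthogonal projection onto the tilted hyperplane
\[
\mathcal H=\ker(\partial\rho-\mu\omega).
\]
This hyperplane equals $\ker\partial\rho$ on $b\Omega$, and $|\nabla P|\leq C$ by \eqref{eq:small}.

\begin{lem}\label{lem:pointwise}
If $\rho_0$ is small enough and $0\leq s\leq n-2$, then every $(n,s)$-form $w$ satisfies
\[
\tr_P\Theta\,|w|^2-\Theta(w,w)\geq-C|w|^2\qquad\text{where }0\leq\rho\leq\rho_0 .
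\]
\end{lem}

\begin{proof}
Let $Y\in\mathcal H$ be a unit vector, and set $L=Y-(Y\rho)N$. Then $L\rho=0$, $|L|=1+O(x)$, and $Y\rho=\mu\omega(Y)=\mu\omega(L)+O(x^2)$. Consequently
\[
G^{-1}\Theta(Y,Y)=H\rho(L,L)+\Big(2\mu-\frac{\mu^2}m\Big)|\omega(L)|^2+O(x^2).
\]
Since $\eps^2\leq x$, we have
\[
2\mu-\frac{\mu^2}m=m-\frac{(m-\mu)^2}m\geq\frac\rho{a+1}-C\eps^2 .
\]
Lemma~\ref{lem:outside} now gives
\begin{equation}\label{eq:YY}
\Theta(Y,Y)\geq G(cx-Cx^2-C\eps^2).
\end{equation}
There is a unit vector $Z\perp\mathcal H$ with $Z=N/|N|+O(x)$. It satisfies
\begin{gather*}
G^{-1}\Theta(Y,Z)=\frac{\omega(Y)}{|N|}\Big(1-\frac\mu m\Big)+O(x)=O\Big(x+\frac{\eps^2}x\Big),\\
G^{-1}\Theta(Z,Z)\leq-\frac cx .
\end{gather*}
Completing the square, we find for all $\zeta\in\cx$ that
\begin{equation}\label{eq:YZ}
\Theta(Y+\zeta Z,Y+\zeta Z)\leq\Theta(Y,Y)+CG(x^3+\eps^2).
\end{equation}

Let $K=C_1G(x^2+\eps^2)$ with $C_1$ large, and let $\Theta_1=(\Theta+KI)(P\cdot,P\cdot)$. By \eqref{eq:YZ}, $\Theta\leq\Theta_1$. By \eqref{eq:YY}, $\Theta_1$ has $n-1$ eigenvalues that are at least $cGx$, and its remaining eigenvalue is zero. Since $s\leq n-2$,
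\[
\Theta(w,w)\leq(\tr\Theta_1-cGx)|w|^2=\big(\tr_P\Theta+(n-1)K-cGx\big)|w|^2 .
\]
For small $\rho_0$ we have $(n-1)K-cGx\leq CG\eps^2\leq C$.
\end{proof}

\subsection{Solvability with mixed boundary conditions}
We recall the framework of \cite{LiSh13} and \cite[Section 5]{ChHa18}. A form $u\in L^2_{0,r}(D)$ lies in $\dom\dbar_\mix$ if its extension by zero across $\Omega$ has its $\dbar$ in $L^2(B)$. This defines a complex of closed, densely defined operators. For a real $\phi\in\mathcal C^\infty(\ol D)$, let $\dbar^*_{\mix,\phi}$ be the adjoint in $L^2(D,e^{-\phi})$, and set
\[
Q(u)=\norm{\dbar_\mix u}_\phi^2+\norm{\dbar^*_{\mix,\phi}u}_\phi^2 .
\]
The forms in $\mathcal C^1(\ol D)$ are dense in the domain of $Q$ for the graph norm \cite[Lemma 3.1]{LiSh13}. Such forms satisfy $\dbar\rho\wedge u=0$ on $b\Omega$ and the $\dbar$-Neumann condition on $bB$. If one of them vanishes near $bB$, then its weighted Hodge dual $w=\star_\phi u$ is an $(n,n-r)$-form with coefficients $\pm e^{-\phi}\ol{u_K}$. It lies in $\dom\dbar^*_{-\phi}$ and satisfies
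\begin{equation}\label{eq:star}
\norm w_{-\phi}=\norm u_\phi,\qquad\norm{\dbar w}^2_{-\phi}+\norm{\dbar^*_{-\phi}w}_{-\phi}^2=Q(u).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:annulus}]
Take $\phi=t|z|^2-abF_\eps(\rho)$. The constants below may depend on $b$, but not on $t$ or $\eps$. Fix a smooth cutoff $\chi_0$ on $\ol D$ which equals $1$ where $\rho\leq\rho_0/2$ and is supported where $\rho<\rho_0$. Let $u\in\mathcal C^1_{0,r}(\ol D)$ lie in the domain of $Q$, and put $u_1=(1-\chi_0)u$ and $u_2=\chi_0u$.

On the support of $u_1$ we have $H\phi\geq(t-C)I$. The Morrey-Kohn-H\"ormander identity on the ball gives $Q(u_1)\geq(t-C)\norm{u_1}_\phi^2$ for large $t$.

Next apply Theorem~\ref{thm:tilted} to $w=\star_\phi u_2$, with $\psi=-\phi$ and $s=n-r\leq n-2$. Since $H\phi=tI+ab\,\Theta$, Lemma~\ref{lem:pointwise} shows that
\[
H\psi(w,w)-\tr_PH\psi\,|w|^2\geq\big(t(n-1-s)-C\big)|w|^2\geq(t-C)|w|^2 .
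\]
With \eqref{eq:star} and $|\nabla P|\leq C$, this yields $Q(u_2)\geq(t-C)\norm{u_2}^2_\phi$.

We also have $Q(u_j)\leq2Q(u)+C\norm u_\phi^2$ for $j=1,2$. We can therefore fix $t$, independently of $\eps$, so that $\norm u^2_\phi\leq Q(u)$. By density, this holds on the whole domain of $Q$.

H\"ormander's Hilbert space argument \cite[Section 1.1]{Hor65} now provides $v_\eps$ with $\dbar_\mix v_\eps=g$ and $\norm{v_\eps}_\phi\leq\norm g_\phi$. Thus
\[
\int_D|v_\eps|^2e^{abF_\eps(\rho)}dV\leq C\int_D|g|^2e^{b\rho^{-a}}dV .
\]
Extend $v_\eps$ by zero across $\Omega$, and let $v$ be a weak limit in $L^2(B)$ along a sequence $\eps\to0$. Then $\dbar v=g$ on $B$, and $v=0$ on $\Omega$. Because the weights increase as $\eps$ decreases, $v$ satisfies the last inequality for each fixed $\eps$. Monotone convergence completes the proof.
\end{proof}

\subsection{Gevrey estimates on the hole}
\begin{proof}[Proof that (c) implies (a)]
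Let $f\in G^\sigma_{0,q}(\ol\Omega)$ be closed, and take $\tilde f$ and $b$ from Lemma~\ref{lem:gevrey}. If $q<n$, apply Proposition~\ref{prop:annulus} to $g=\dbar\tilde f$ to obtain $v$. If $q=n$, set $v=0$. The form $\tilde f-v$ is closed on $B$ and equals $f$ on $\Omega$.

Let $u$ be the $L^2$-minimal solution of $\dbar u=\tilde f-v$ on $B$. Then $\vartheta u=0$, where $\vartheta$ is the formal adjoint of $\dbar$. Hence $-\frac14\Delta u=\vartheta\tilde f-\vartheta v$ on $B$. Extend $v$ by zero outside $B$, and let $\mathcal E=c_n|z|^{2-2n}$ be the fundamental solution of $-\frac14\Delta$. On $B$ we have
\[
u=\mathcal E*\vartheta\tilde f-\mathcal E*\vartheta v+u_0,
\]
where $u_0$ has harmonic coefficients. The first term is of class $G^\sigma$, because all derivatives can be put on $\tilde f$. The last term is real-analytic near $\ol\Omega$.

For the middle term, note that $|z-\zeta|\geq c\rho(\zeta)$ for $z\in\Omega$ and $\zeta\in D$. If $|\alpha|=k$, then on $\Omega$
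\begin{align*}
|\partial^\alpha(\mathcal E*\vartheta v)|&\leq C^{k+1}k!\int_D|v|\,\rho^{-k-2n+1}dV\\
&\leq C^{k+1}k!\,\sup_{y>0}y^{-k-2n+1}e^{-by^{-a}/2}\leq C^{k+1}(k!)^{1+1/a}.
\end{align*}
The second step uses the Cauchy-Schwarz inequality, and $C$ may grow from one step to the next. Since $1+1/a=\sigma$, we conclude that $u\in G^\sigma_{0,q-1}(\ol\Omega)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Necessity}

\subsection{The division problem}
We use the Koszul complex, as in \cite{Hor67}.

\begin{proof}[Proof that (a) implies (b)]
Let $\xi_j=\ol{(z_j-\zeta_j)}/|z-\zeta|^2$. These functions are real-analytic and homogeneous of degree $-1$ in $z-\zeta$. So $|\partial^\alpha\xi_j|\leq C^{k+1}k!\,d^{-k-1}$ on $\Omega$ for $|\alpha|=k$. We also have
\[
d^{-k}(k!)^{1-\sigma}=\big(d^{-ak}/k!\big)^{\sigma-1}\leq\exp\big((\sigma-1)d^{-a}\big).
\]
It follows that $\norm{\xi_j}_{\sigma,A}\leq\exp(Cd^{-a})$, with $A$ and $C$ independent of $\zeta$.

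Consider forms with values in the exterior algebra of $\cx^n$. Let $\iota$ be contraction with $z-\zeta$, and let $\xi=\sum\xi_je_j$. Both $\iota$ and $\xi\wedge{}$ act on the values only. Then $\iota$ commutes with $\dbar$, and $\iota(\xi\wedge\cdot)+\xi\wedge\iota=I$. Define $b_1=\xi$ and $b_{r+1}=\xi\wedge\dbar b_r$. Thus $b_r$ is a $\Lambda^r\cx^n$-valued $(0,r-1)$-form, and $b_{n+1}=0$. Induction gives $\iota b_1=1$ and $\iota b_{r+1}=\dbar b_r$.

Starting with $c_{n+1}=0$, use Lemma~\ref{lem:gevrey}(ii) to solve
\[
\dbar c_r=b_r-\iota c_{r+1},\qquad r=n,n-1,\dots,2 .
\]
Each right side is closed, by the preceding equation and $\iota^2=0$. Finally, $g=b_1-\iota c_2$ is holomorphic and $\iota g=1$. We have used a fixed number of products, derivatives and solutions. Each of these operations is bounded from a given space $G^{\sigma,A}$ into a larger one. Hence $\norm g_{\sigma,A'}\leq\exp(C'd^{-a})$, with $A'$ and $C'$ independent of $\zeta$.
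\end{proof}

It remains to show that (b) implies (c). From now on we assume (b), and $\rho$ is the signed distance function near $b\Omega$. In particular $|N|=2$.

\subsection{A plurisubharmonic function of a point and a direction}
Consider the real submanifold of $\cx^{2n}$
\[
\mathcal M=\{(z,X):z\in b\Omega,\ X\rho(z)\text{ is real and positive}\}.
\]
Given an integer $k\geq1$, define functions on $\mathcal M$ by
\[
\delta=X\rho(z),\qquad\theta=\log(k^{\sigma-1}\delta),\qquad\ell=\log(|X|/\delta).
\]
Note that $\ell\geq\log2$, with equality when $X=\delta N$. For $R\geq2$, let $\mathcal K\subset\mathcal M$ be the compact set where $0\leq\theta\leq2R$ and $\ell\leq R$.

\begin{prop}\label{prop:U}
There is a constant $C_0$ with the following property. For every $R\geq2$ there are an integer $k$ and a smooth plurisubharmonic function $U$, defined near $\mathcal K$ in $\cx^{2n}$, such that
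\[
C_0^{-1}e^{-\theta/\sigma}\leq-U\leq C_0e^{-\theta/\sigma}\qquad\text{on }\mathcal K .
\]
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of holomorphic functions $u$ with $\norm u_{\sigma,A}\leq1$, where $A$ comes from (b). For $u\in\mathcal B$ put
\[
T_ku(z,X)=\frac1{k!}\frac{d^k}{ds^k}u(z+sX)\Big|_{s=-1}.
\]
This function is holomorphic on $\{(z,X):z-X\in\Omega\}$. Below, constants do not depend on $R$. The symbol $o(\cdot)$ refers to $k\to\infty$ with $R$ fixed, uniformly on $\mathcal K$ and $\mathcal B$.

On $\mathcal K$ we have $\delta=o(1)$ and $|X|\leq e^R\delta$. Hence
\begin{equation}\label{eq:line}
\rho(z+sX)=2\delta\Re s+o(\delta)\qquad\text{for }s\in\cx,\ |s|\leq3 .
\end{equation}
In particular, $z-X\in\Omega$ for large $k$. Set $y=e^{-\theta/\sigma}$, which lies in $[e^{-2R/\sigma},1]$. Since $a(\sigma-1)=1$,
\begin{equation}\label{eq:scale}
(\delta y)^{-a}=ky .
\end{equation}

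We first bound $T_ku$ from above. Extend $u$ by Lemma~\ref{lem:gevrey}(i), and let $F(s)=\tilde u(z+sX)$. The Cauchy-Pompeiu formula on the disc $|s+1|\leq2$ gives
\[
|T_ku|\leq C2^{-k}+C\sup_{|s+1|\leq2}\frac{|F_{\bar s}(s)|}{|s+1|^{k+1}} .
\]
Where $|s+1|\geq1+y$, the quotient is at most $C(1+y)^{-k}\leq Ce^{-ky/2}$. Suppose instead that $|s+1|\leq1+y$ and $F_{\bar s}(s)\neq0$. Then \eqref{eq:line} shows that $|s+1|\geq1-o(1)$ and that $0<\rho(z+sX)\leq3\delta y$. By \eqref{eq:scale}, the quotient is at most $\exp(-3^{-a}bky+o(k))$. Altogether, for large $k$,
\begin{equation}\label{eq:upper}
\tfrac1k\log|T_ku|\leq-cy\qquad\text{on }\mathcal K,\text{ for all }u\in\mathcal B .
\end{equation}

For a lower bound, fix $(z,X)\in\mathcal K$ and let $\zeta=z+yX$. By \eqref{eq:line}, $\dist(\zeta,\Omega)\geq\delta y$ for large $k$. Take $g_1,\dots,g_n$ from (b), and put $u_0=\sum X^jg_j$. Then $\norm{u_0}_{\sigma,A}\leq e^{Cky}$ by \eqref{eq:scale}. For $s$ near $-1$, the equation in (b) says that $u_0(z+sX)=1/(s-y)$. Thus $|T_ku_0(z,X)|=(1+y)^{-k-1}\geq e^{-2ky}$. The function $u=e^{-Cky}u_0$ lies in $\mathcal B$ and satisfies $\frac1k\log|T_ku(z,X)|\geq-(C+2)y$.

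Now fix a large $k$. By compactness, there are $u_1,\dots,u_J\in\mathcal B$ such that $\max_j\frac1k\log|T_ku_j|\geq-(C+3)y$ on all of $\mathcal K$. In view of \eqref{eq:upper}, we may take
\[
U=\frac1{2mk}\log\sum_{j=1}^J|T_ku_j|^{2m}
\]
with a sufficiently large integer $m$.
\end{proof}

\subsection{Lifting null vectors}
\begin{lem}\label{lem:lift}
Let $(z,X)\in\mathcal M$, let $L\in\Nul_z$ be a unit vector, and write $\omega=\omega(L)$ and $\kappa=\kappa(L)$. There is a smooth map $\Gamma$ from a neighborhood of $0\in\cx$ into $\mathcal M$ that agrees to second order at $0$ with a holomorphic curve
\[
t\mapsto(z+tL+t^2z_2,\ X+tX_1+t^2X_2),\qquad X_1=(\delta\omega-\rho_{XL})N(z).
\]
For a smooth function $\Psi$ on $\mathcal M$, write $\Psi'$ and $\Psi''$ for the values at $t=0$ of $\partial_t(\Psi\circ\Gamma)$ and $\partial_t\partial_{\bar t}(\Psi\circ\Gamma)$. Then
\[
\theta'=\omega,\qquad\theta''=\kappa,\qquad|\ell'|+|\ell''|\leq C,
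\]
where $C$ depends only on $\Omega$. If $\Psi$ depends only on $z$, then $\Psi'=L\Psi$ and $\Psi''=H\Psi(L,L)$.
\end{lem}

\begin{proof}
Denote the holomorphic curve by $(z(t),X(t))$. The choice $z_2=-\frac12\rho_{LL}N(z)$ gives $\rho(z(t))=O(|t|^3)$. Let $\Lambda(t)=\sum X^j(t)\rho_j(z(t))$. By \eqref{eq:null}, at $t=0$ we have
\begin{gather*}
\Lambda_t=X_1\rho+\rho_{XL}=\delta\omega,\qquad\Lambda_{\bar t}=H\rho(X,L)=\delta\ol\omega,\\
\Lambda_{t\bar t}=\rho_{XL\bar L}+H\rho(X_1,L)=\delta(\kappa+|\omega|^2).
\end{gather*}
Choose $X_2\in\cx N(z)$ so that the coefficients of $t^2$ and $\bar t^2$ in $\Lambda$ are conjugate. Then $\Lambda$ is real up to $O(|t|^3)$. The equations $\rho(z)=0$ and $\operatorname{Im}X\rho(z)=0$ have independent differentials. So a change of size $O(|t|^3)$ moves the curve into $\mathcal M$, and this defines $\Gamma$.

The values of $\theta'$ and $\theta''$ are those of the corresponding derivatives of $\log\Lambda$. Since $|X_1|\leq C|X|$, the quantities $(\log|X|)'$ and $(\log|X|)''$ are bounded, and hence so are $\ell'$ and $\ell''$. The last assertion holds because $z(t)$ is holomorphic.
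\end{proof}

\subsection{An approximate solution of the differential inequality}
\begin{prop}\label{prop:approx}
There is a constant $C_3$ such that, for every small $\eps>0$, some real $h\in\mathcal C^\infty(b\Omega)$ satisfies $|h|\leq C_3$ and
\begin{equation}\label{eq:approx}
\kappa(L)+Hh(L,L)-\frac1\sigma|\omega(L)+Lh|^2\geq-C_3\eps\big(1+|Lh|^2\big)
\end{equation}
for all unit null vectors $L$.
\end{prop}

\begin{proof}
Let $C_1=\sigma\log C_0$ and $R=2+(2C_1+1)/\eps$. Take $k$ and $U$ from Proposition~\ref{prop:U}. On $\mathcal K$ define
\[
V=-\sigma\log(-U)-\theta,\qquad\Pi=\ell+\sqrt{1+(\theta-R)^2},\qquad V_\eps=V-\eps\Pi .
\]
Then $|V|\leq C_1$. In the notation of Lemma~\ref{lem:lift}, plurisubharmonicity gives $U''\geq0$ at interior points of $\mathcal K$. Since $U=-e^{-(V+\theta)/\sigma}$, this means that
\[
\kappa+V''\geq\frac1\sigma|\omega+V'|^2 .
\]
The quantities $\Pi'$ and $\Pi''$ are bounded independently of $R$ and $k$. So there is a constant $C_2$, independent of $\eps$, with
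\begin{equation}\label{eq:Veps}
\kappa+V_\eps''-\frac1\sigma|\omega+V_\eps'|^2+C_2\eps|V_\eps'|^2\geq-C_2\eps .
\end{equation}
For a function $\varphi$ on an open subset of $b\Omega$ and a unit null vector $L$, put
\[
\mathcal D\varphi(L)=\kappa(L)+H\varphi(L,L)-\frac1\sigma|\omega(L)+L\varphi|^2+C_2\eps|L\varphi|^2 .
\]
We assume that $C_2\eps<1/\sigma$, so that this expression is concave in $L\varphi$.

\emph{Step 1: maximizing over the fibers.} Let
\[
h_0(z)=\max\{V_\eps(z,X):(z,X)\in\mathcal K\},
\]
and let $\Sigma\subset\mathcal K$ be the set of pairs at which the maximum is attained. At the point with $X=\delta N$ and $\theta=R$ we have $\Pi\leq2$. Hence $-C_1-2\eps\leq h_0\leq C_1$. On the boundary of $\mathcal K$ in $\mathcal M$ we have $\Pi\geq R$, and so $V_\eps<-C_1-2\eps$ there. Thus $\Sigma$ lies in the interior of $\mathcal K$. It follows that $h_0$ is continuous and that $\Sigma$ is compact.

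\emph{Step 2: smooth minorants.} Let $\nu=(z_0,X_0)\in\Sigma$. Write $\delta_0$, $N_0$ and $\omega_0$ for the values of $\delta$, $N$ and $\omega$ at this point. For $z$ near $z_0$, define
\[
S_\nu(z)=X_0+c_\nu(z)N_0,\qquad c_\nu(z)=\frac{\delta_0\big(1+2\Re\omega_0(z-z_0)\big)-X_0\rho(z)}{N_0\rho(z)} .
\]
Then $S_\nu(z_0)=X_0$, and $\sum_jS_\nu^j(z)\rho_j(z)$ is real. By compactness there is $r_0>0$ such that $(z,S_\nu(z))$ lies in the interior of $\mathcal K$ whenever $\nu\in\Sigma$, $z\in b\Omega$ and $|z-z_0|<r_0$. The function $h_\nu(z)=V_\eps(z,S_\nu(z))$ is smooth, and its derivatives are jointly continuous in $(\nu,z)$. It satisfies $h_\nu\leq h_0$, with equality at $z_0$.

Let $L\in\Nul_{z_0}$ be a unit vector, and let $\Gamma=(\Gamma_1,\Gamma_2)$ be its lift through $\nu$. By \eqref{eq:null}, at $z_0$ we have
\[
Lc_\nu=\delta_0\omega(L)-\rho_{X_0L},\qquad\ol Lc_\nu=0 .
\]
Hence $S_\nu(\Gamma_1(t))-\Gamma_2(t)=O(|t|^2)$. These two vectors lie in the same fiber of $\mathcal M\to b\Omega$, and the fibers are convex. The derivative of $V_\eps$ along the fiber vanishes at $\nu$, so it is $O(|t|)$ on the segment joining them. Therefore
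\[
h_\nu(\Gamma_1(t))=V_\eps(\Gamma(t))+O(|t|^3).
\]
Now \eqref{eq:Veps} gives $\mathcal Dh_\nu(L)\geq-C_2\eps$.

Put $\hat h_\nu=h_\nu-\eps|z-z_0|^2$. Then $\mathcal D\hat h_\nu(L)\geq-(C_2+1)\eps$ for unit $L\in\Nul_{z_0}$. We claim that there is $0<r<\min(r_0,1)$ such that, for all $\nu\in\Sigma$,
\begin{equation}\label{eq:local}
\mathcal D\hat h_\nu(L)\geq-(C_2+2)\eps\qquad\text{if }|z-z_0|<r,\ L\in\Nul_z,\ |L|=1 .
\end{equation}
If not, take counterexamples with $|z-z_0|\to0$. Both $\Sigma$ and the set of unit null vectors are compact. A limit of the counterexamples then contradicts the inequality at $z_0$.

\emph{Step 3: patching.} We use Richberg's method \cite{Ric68}. The open sets
\[
\{z\in b\Omega:|z-z_0|<r/2,\ \hat h_\nu(z)>h_0(z)-\eps r^2/8\},\qquad\nu\in\Sigma,
\]
cover $b\Omega$. Choose a finite subcover, indexed by $\nu_1,\dots,\nu_J$, and regard each $\hat h_{\nu_i}$ as defined on its ball of radius $r$. Outside the concentric ball of radius $r/2$ we have $\hat h_{\nu_i}\leq h_0-\eps r^2/4$. So the regularized maximum \cite[Lemma I.5.18]{Dem12} of these functions, with parameter $\eps r^2/16$, is a smooth function $h$ on $b\Omega$. It satisfies $|h-h_0|\leq\eps$.

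The regularized maximum is convex and nondecreasing, and it commutes with adding a common constant. At each point there are therefore weights $\lambda_i\geq0$ of sum $1$ such that
\[
Lh=\sum\lambda_iL\hat h_{\nu_i},\qquad Hh(L,L)\geq\sum\lambda_iH\hat h_{\nu_i}(L,L).
\]
By concavity and \eqref{eq:local}, $\mathcal Dh\geq-(C_2+2)\eps$. This proves \eqref{eq:approx}.
\end{proof}

\subsection{The strict inequality}
The bound for $h$ in Proposition~\ref{prop:approx} does not depend on $\eps$. This lets us remove the error term and reach the endpoint.

\begin{proof}[Proof that (b) implies (c)]
For a unit null vector $L$, define a linear operator on real functions by
\[
\mathcal L\Phi=-\sigma H\Phi(L,L)+2\Re\big(\ol{\omega(L)}\,L\Phi\big)+\Big(\kappa(L)-\frac1\sigma|\omega(L)|^2\Big)\Phi .
\]
Direct computation shows that for every smooth $h$,
\begin{equation}\label{eq:linear}
\mathcal Le^{-h/\sigma}=e^{-h/\sigma}\Big(\kappa(L)+Hh(L,L)-\frac1\sigma|\omega(L)+Lh|^2\Big).
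\end{equation}
Take $h$ from Proposition~\ref{prop:approx}, with $C_3\eps\leq1/(2\sigma)$. In what follows, constants are independent of $\eps$ and $L$. From \eqref{eq:approx} we get
\[
\mathcal Le^{-h/\sigma}\geq-C\eps(1+|Lh|^2),\qquad Hh(L,L)\geq-C .
\]
Let $v=h+K|z|^2$. For a fixed large $K$,
\[
-\mathcal Le^v\geq e^v\Big(\sigma K-C+\frac\sigma2|Lv|^2\Big)\geq c\,(1+|Lh|^2).
\]
Since $|h|\leq C_3$, there is $c_1>0$, independent of $\eps$, such that $\Phi=e^{-h/\sigma}-c_1e^v$ is positive on $b\Omega$. It satisfies
\[
\mathcal L\Phi\geq(cc_1-C\eps)(1+|Lh|^2),
\]
and the right side is positive for small $\eps$. Let $\tilde h$ be a smooth extension of $-\sigma\log\Phi$ to $\cx^n$. By \eqref{eq:linear} and Lemma~\ref{lem:null}, the defining function $e^{\tilde h}\rho$ satisfies \eqref{eq:S}. Hence $\sigma>\gamma(\Omega)$, and the proof of Theorem~\ref{thm:main} is complete.
\end{proof}

\section{Computing the Critical Order}

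\subsection{A general bound: Proof of Corollary~\ref{cor:bound}}
Let $\rho$ be the signed distance near $b\Omega$, and let $L$ be a unit null vector. Put $\Xi=\sum_j|L\rho_j|^2$. Since $L=\sum L^kL_k$, we have $\Xi\leq\eta_0^2$. Differentiate the identity $\sum|\rho_j|^2=\frac14$ in the direction $L$, and then in the direction $\ol L$. Using \eqref{eq:null}, we find
\[
\rho_{NL}=-\omega(L),\qquad\tfrac12\Re\rho_{NL\bar L}+\Xi+\tfrac14|\omega(L)|^2=0 .
\]
The first equation gives $|\omega(L)|\leq2\eta_0$. The second, with \eqref{eq:null} for $X=N$, gives $\kappa(L)=\frac12|\omega(L)|^2-2\Xi\geq-2\eta_0^2$.

Center the ball of radius $R$ at the origin, and take $h=4\eta_0^2|z|^2$. Then
\[
\kappa(L)+Hh(L,L)\geq2\eta_0^2,\qquad|\omega(L)+Lh|\leq2\eta_0(1+2R\eta_0).
\]
So $e^h\rho$ satisfies \eqref{eq:S} when $\sigma>2(1+2R\eta_0)^2$, and Theorem~\ref{thm:main} applies.\qed

\subsection{Worm domains: Proof of Corollary~\ref{cor:worm}}
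The computation is of the same kind as those in \cite{Liu19,Yum19}. Put $\theta=\log|z|^2$ and $\theta_0=\beta-\pi/2$. The domain $W_\beta$ is bounded and pseudoconvex with smooth boundary. Its weakly pseudoconvex points form the annulus $\{w=0,\ |\theta|\leq\theta_0\}$; see \cite{DiFo77} and \cite[Section 6.4]{ChSh01}. Near the boundary we use the defining function
\[
\rho=|w|^2-2\Re(we^{-i\theta})+\chi(\theta).
\]
On the annulus, the null space is spanned by $L=z\,\partial/\partial z=\partial/\partial\zeta$, where $\zeta=\log z$. Since $\rho_w=-e^{-i\theta}$ on $\{w=0\}$, we get $\kappa(L)=0$ and $\omega(L)=i$. Thus $e^h\rho$ satisfies \eqref{eq:S} exactly when
\[
h_{\zeta\bar\zeta}>\frac1\sigma|i+h_\zeta|^2\qquad\text{on the annulus}.
\]

This inequality survives averaging over $\arg z$, so we may assume that $h$ is a function of $\theta=\zeta+\bar\zeta$. It then becomes
\[
\frac{d}{d\theta}\arctan\frac{dh}{d\theta}>\frac1\sigma\qquad\text{on }[-\theta_0,\theta_0],
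\]
which forces $2\theta_0/\sigma<\pi$. Conversely, if $2\theta_0/\pi<\sigma'<\sigma$, then $h=-\sigma'\log\cos(\theta/\sigma')$ is a solution. Hence
\[
\gamma(W_\beta)=\frac{2\theta_0}\pi=\frac{2\beta}\pi-1 .
\]
The corollary now follows from Theorem~\ref{thm:main}, because for $n=2$ the proof that (a) implies (b) uses only $(0,1)$-forms.\qed

\end{document}
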